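# Hitting minors within O(log OPT · log log OPT) in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite family $\mathcal F$ of graphs, we give a deterministic polynomial-time $O(\log \mathrm{OPT}\,\log\log \mathrm{OPT})$-approximation for deleting the fewest vertices to destroy all $\mathcal F$-minors. The same holds for topological minors. No polynomial-time polylogarithmic approximation was known even for Vertex Planarization. The guarantee is relative to the natural linear program, so it also gives a fractional Erdős–Pósa theorem with bound $O(k\log k\log\log k)$. This bound is optimal up to the last factor.

## 1. Introduction

Fix a finite nonempty family $\mathcal F$ of nonempty graphs. Let $\mathcal G$ be the class of graphs with no member of $\mathcal F$ as a minor, or the class with no member of $\mathcal F$ as a topological minor. An *obstruction* in an $n$-vertex graph $G$ is a set $U\subseteq V(G)$ with $G[U]\notin\mathcal G$.

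Let $\tau(G)=\mathrm{OPT}$ be the least size of a set $Z$ with $G-Z\in\mathcal G$. Let $\tau^*(G)\le\tau(G)$ be the least total weight of a function $y:V(G)\to\mathbb R_{\ge0}$ that gives every obstruction weight at least 1.

### Previous results

If an excluded minor is planar, there are constant-factor approximations [2, 3]. They rely on $\mathcal G$ having bounded treewidth. Beyond that case, work has concentrated on Vertex Planarization, where $\mathcal F=\{K_5,K_{3,3}\}$. The best known results for it are the following.

| Ratio | Running time | Source |
|---|---|---|
| $O(n^\varepsilon)$ | randomized polynomial | Kawarabayashi–Sidiropoulos [4] |
| $\log^{O(1)}n$ | randomized $n^{O(\log n/\log\log n)}$ | [4] |
| $\Delta^{O(1)}\log^{3.5}n$, for maximum degree $\Delta$ | polynomial | Kawarabayashi–Sidiropoulos [5] |
| $O(\mathrm{OPT}^\varepsilon)$ | randomized polynomial | Jansen–Włodarczyk [6] |
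| $O(\log^{32}\mathrm{OPT})$ | randomized quasi-polynomial | [6] |

For an arbitrary minor-closed class, Morelle, Sau, Stamoulis and Thilikos [1] solve the problem exactly in time $2^{\mathrm{poly}(\mathrm{OPT})}n^2$. To my knowledge, no polylogarithmic approximation was known in this generality, even in quasi-polynomial time.

Liu's half-integral Erdős–Pósa theorem [7] bounds $\tau$ by some function of $\tau^*$. For minors, Paul, Protopapas, Thilikos and Wiederrecht [8] gave an explicit exponential bound. For planar minors, an $O(k\log k)$ bound holds even for integral packings [9].

### New results

Write $\Lambda(t)=\ln(t+16)\cdot\ln\ln(t+16)$.

**Theorem 1.** There is a deterministic algorithm, running in time $f(\mathcal F)\,n^{O(1)}$, that finds a set $Z$ with $G-Z\in\mathcal G$ and
$$|Z|=O_{\mathcal F}\big(\tau^*(G)\,\Lambda(\tau^*(G))\big).$$
In particular, it is an $O_{\mathcal F}(\log\mathrm{OPT}\,\log\log\mathrm{OPT})$-approximation.

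A *fractional packing* assigns nonnegative values to obstructions so that the total at each vertex is at most 1. By LP duality, its maximum value is $\tau^*$.

**Corollary 2.** For every graph $H$ and every $k\ge1$, every graph has either a fractional packing of $H$-minors of value $k$, or a set of $O_H(k\Lambda(k))$ vertices meeting all $H$-minors. The same holds for subdivisions of $H$.

For minors, $\Omega(k\log k)$ vertices are necessary whenever $H$ has a cycle (Section 5).

The main structural result extends low-diameter decomposition from one path to several disjoint paths. An *$h$-linkage* is a subgraph consisting of at most $h$ vertex-disjoint paths, where one-vertex paths are allowed. Two linkages are *equivalent* if their paths join the same pairs of ends.

**Theorem 3.** For every $h$ there is a constant $c$ with the following property. Every graph $G$ with nonnegative rational vertex weights of total $m$ has a set $Z$ of $O_h(m\Lambda(m))$ vertices such that every $h$-linkage in $G-Z$ is equivalent to a linkage in $G-Z$ of weight at most $c$.

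Finally, we approximate two other measures of distance to $\mathcal G$. Call $X\subseteq V(G)$ *admissible* if every component of $G-X$ is in $\mathcal G$. Its *torso* is obtained from $G[X]$ by turning the neighbourhood of each such component into a clique. The *$\mathcal G$-treewidth* of $G$ is the least treewidth of the torso of an admissible set, and the *elimination distance* to $\mathcal G$ is the least treedepth of such a torso. The algorithms of [1, 10] for these parameters take time at least exponential in their value.

**Theorem 4.** Let $\mathcal G$ be a fixed proper minor-closed class. Let $G$ have $\mathcal G$-treewidth $t$ and elimination distance $e$. In polynomial time one can find an admissible set together with a tree decomposition of its torso of width $O((t+1)\Lambda(t))$ and an elimination forest of its torso of depth $O(e\Lambda(e)\log n)$.

### Method

The algorithm of [1] pairs the irrelevant vertex technique with a flow computation that tests for many disjoint paths to a wall. Either outcome makes progress. Its walls must grow with the solution size, and a vertex that is irrelevant for optimal solutions need not be irrelevant for approximate ones.

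We apply the irrelevant vertex technique to a single obstruction, weighted by a candidate LP solution. A minimum-cost flow computation either finds a sparse cut or joins pieces of the obstruction by many light disjoint paths. In the second case, a grid of constant size and the irrelevant vertex theorem yield a lighter obstruction. The main work, in Section 3, is to show that rerouting can discard a whole unit of *weight*, rather than just one vertex.

## 2. Preliminaries

Weights are nonnegative and rational. The weight of a subgraph is the total weight of its vertices. A vertex set is *connected* if it is nonempty and induces a connected graph. "Polynomial time" allows a multiplicative factor depending on $h$ or $\mathcal F$.

We use three results from graph minor theory.

**Fact A** (irrelevant vertex theorem [11, 12]; see [13] for bounds). For every $h$ there is $w\ge1$ such that, if $L$ is an $h$-linkage in a graph $J$ of treewidth greater than $w$, then some linkage in $J$ equivalent to $L$ misses a vertex of $J$.

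**Fact B** ([11, 14]). For patterns of fixed size, one can find in polynomial time any of the following, or decide that none exists: disjoint paths with prescribed ends, a minor model with prescribed roots, a subdivision, and an immersion. The degree of the polynomial is an absolute constant.

A *separation* of $J$ is a pair $(A,B)$ of edge-disjoint subgraphs with union $J$. Its *order* is $|V(A\cap B)|$. A *tangle of order $\theta$* is a set $\mathcal T$ of separations of order less than $\theta$ such that:

- $\mathcal T$ contains $(A,B)$ or $(B,A)$ for every such separation;
- $A_1\cup A_2\cup A_3\ne J$ for any three members $(A_i,B_i)$;
- $V(A)\neq V(J)$ for every member $(A,B)$.

**Fact C** (Marx, Seymour and Wollan [15, 1.2]). For every $g$ there is $\theta\ge g$ with the following property. Let $\mathcal T$ be a tangle of order $\theta$ in $J$, and let $X$ be a set of $g$ vertices. Suppose no $(A,B)\in\mathcal T$ of order less than $g$ has $X\subseteq V(A)$. Then $J$ has a minor model of the $g\times g$ grid in which each branch set of the first column contains a vertex of $X$.

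## 3. Rerouting away from weight

Fix $h\ge1$, take $w$ from Fact A, and put $r=2w+3$. The first lemma is a variant of a known minimal-linkage argument; compare [16].

**Lemma 5.** Let $L$ be an $h$-linkage in $J$, and let $\mathcal B$ be a family of disjoint connected sets. In polynomial time one can find an equivalent linkage $L'$ with the following properties.

(a) Form a graph on the members of $\mathcal B$ that meet $L'$, joining two members when $J$ has an edge between them. This graph has treewidth at most $w$.

(b) There do not exist $r$ members of $\mathcal B$ and $r$ disjoint subpaths of $L'$ such that each of these members meets each of these subpaths.

*Proof.* Extend $\mathcal B$ by singletons to a partition of $V(J)$. A *visit* of a linkage $K$ is a maximal subpath of $K$ inside one part.

Build a minor $J_K$ as follows. Delete the parts that miss $K$. Split each remaining part into connected *cells*, each containing exactly one visit, by growing the visits inside the part. Contract every cell. Then $K$ becomes a spanning $h$-linkage $K^*$ of $J_K$, and $|V(J_K)|$ is the number of visits of $K$.

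Suppose some linkage of $J_K$ equivalent to $K^*$ misses a vertex. We can find one by Fact B. Lift it to $J$, using a single subpath in each cell that it traverses. The result is equivalent to $K$ and has fewer visits.

Start with $K=L$ and repeat this step. After at most $|V(J)|$ steps we reach a linkage $L'$ to which it does not apply. By Fact A, $J_{L'}$ has treewidth at most $w$. The graph in (a) is a minor of $J_{L'}$, which proves (a).

Suppose $B_1,\dots,B_r$ and $P_1,\dots,P_r$ violate (b). Let $B_i^*$ and $P_j^*$ be their images in $J_{L'}$. The sets $B_i^*$ are disjoint. No $P_j$ lies inside one part, so $P_j$ contains an end of every visit that it meets. Hence each vertex of $J_{L'}$ lies in at most two of the $P_j^*$.

The sets $B_i^*\cup P_j^*$ are connected and pairwise intersect. By the Helly property of subtrees, every tree decomposition of $J_{L'}$ has a bag meeting all of them. But a bag of at most $w+1$ vertices misses some $B_i^*$ and some $P_j^*$, because $r>2(w+1)$. This is a contradiction. ∎

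The next lemma starts with a connected set that the linkage does not use. We use that set to free an interval of the linkage, use the freed interval to free another, and continue until a unit of weight is unused.

**Lemma 6.** There is an integer $\Gamma=\Gamma(h)$ with the following property. Let $J$ have vertex weights $\mu$, let $D$ be a connected set, and let $L$ be an $h$-linkage in $J-D$. Let $\mathcal B$ be a family of disjoint connected sets in $J-D$, each adjacent to $D$ and of weight at most 3, with total weight at least $\Gamma$. Then in polynomial time one can find a linkage $L'$ in $J$, equivalent to $L$, with
$$\mu(V(J)\setminus V(L'))\ge1.$$

*Proof.* Put $\Gamma_r=3r$ and $\Gamma_s=(h+s)(\Gamma_{s+1}+7)+1$ for $s=r-1,\dots,0$. Let $\Gamma=\Gamma_0$.

Apply Lemma 5 to $L$ and $\mathcal B$ in $J-D$, obtaining $L_0$. Put $D_0=D$ and $\mathcal B_0=\mathcal B$. We construct $L_s,D_s,\mathcal B_s$ satisfying the following conditions, which hold for $s=0$.

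1. $L_s$ is equivalent to $L$, and $D_s$ is a connected set disjoint from $L_s$.
2. $D_1,\dots,D_s$ are the vertex sets of disjoint subpaths of $L_0$, and $R_s:=L_0-(D_1\cup\dots\cup D_s)$ is a subgraph of $L_s$.
3. $\mathcal B_s$ consists of disjoint connected sets, each disjoint from and adjacent to $D_s$, with total weight at least $\Gamma_s$.
4. Every $B\in\mathcal B_s$ satisfies $B\cap V(L_s)\subseteq V(R_s)$ and lies in a member of $\mathcal B$ that meets each of $D_1,\dots,D_s$.

We stop as soon as a constructed linkage misses weight at least 1. Suppose $s<r$ and we have not stopped.

The members of $\mathcal B_s$ that miss $L_s$ have total weight less than 1. In every other member $B$, choose a path $Q_B$ that starts at a neighbour of $D_s$ and meets $L_s$ exactly in its last vertex $u_B$. By condition 4, $u_B\in V(R_s)$.

The graph $R_s$ has at most $h+s$ components, all of them paths. So for some component $P$, the family $\mathcal C=\{B:u_B\in V(P)\}$ has total weight at least
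$$\frac{\Gamma_s-1}{h+s}=\Gamma_{s+1}+7.$$
In particular, $|\mathcal C|\ge3$.

Choose $B',B''\in\mathcal C$ so that $u_{B'}$ and $u_{B''}$ are the first and last of these vertices along $P$. Let $D_{s+1}$ be the interior of the subpath of $P$ between them. It is nonempty and meets every other member of $\mathcal C$.

There is a $u_{B'}$–$u_{B''}$ path inside $V(Q_{B'})\cup D_s\cup V(Q_{B''})$, and its interior avoids $L_s$. Substitute it for that subpath of $P$, obtaining $L_{s+1}$. Conditions 1 and 2 hold. If $\mu(D_{s+1})\ge1$, we stop.

Otherwise, let $\mathcal B_{s+1}$ consist of the vertex sets of the components of $J[B\setminus D_{s+1}]$, over all $B\in\mathcal C\setminus\{B',B''\}$. Each is adjacent to $D_{s+1}$, because $B$ is connected and meets $D_{s+1}$. Their total weight is at least $(\Gamma_{s+1}+7)-6-1$, so condition 3 holds. The new vertices of $L_{s+1}$ lie in $D_s\cup B'\cup B''$, which all members of $\mathcal B_{s+1}$ avoid. Since each such $B$ meets $D_{s+1}$, condition 4 holds too.

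Suppose we reach $s=r$ without stopping. The members of $\mathcal B_r$ have total weight at least $3r$, so they lie in at least $r$ distinct members of $\mathcal B$. Each of these meets all of $D_1,\dots,D_r$. This contradicts Lemma 5(b) for $L_0$. ∎

To obtain the family $\mathcal B$ we need an elementary confluent-flow statement; compare [17].

**Lemma 7.** Let $I_1,\dots,I_N$ be disjoint paths, and let $a_j$ be an end of $I_j$. Let $\mu$ be a weight function supported on these paths, with $1\le\mu(I_j)\le2$ for all $j$. Let $Q_1,\dots,Q_N$ be pairwise disjoint paths, where $Q_j$ ends at $a_j$. They may meet the paths $I_i$ arbitrarily.

In polynomial time one can find disjoint connected sets $B_1,\dots,B_N$ such that $B_j$ contains the first vertex of $Q_j$, each $\mu(B_j)\le3$, and $\sum_j\mu(B_j)\ge N/2$.

*Proof.* Orient each $I_j$ away from $a_j$. Maintain a nonempty prefix $Q'_j$ of each $Q_j$, initially the whole path. Call the vertices of these prefixes *active*.

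The *tail* of an active vertex $v$ on some $I_i$ consists of $v$ and the vertices after it on $I_i$, stopping before the next active vertex if there is one. The tail of any other active vertex $v$ is $\{v\}$. Each tail has weight at most 2. Let $B_j$ be the union of the tails of the vertices of $Q'_j$. These sets are disjoint and connected.

While some $\mu(B_j)>3$, delete the last vertex of $Q'_j$. This prefix has at least two vertices, so it stays nonempty. The tails of the remaining active vertices can only grow. Thus $\mu(B_j)$ stays above 1, and no other $B_i$ shrinks.

When the process ends, every $\mu(B_j)\le3$. If $Q_j$ was ever shortened, then $\mu(B_j)\ge1$. If it was not, then $a_j$ is active, so $I_j$ is covered by tails. One of these cases occurs for at least $N/2$ indices, and either gives total weight at least $N/2$. ∎

**Lemma 8 (rerouting).** There are integers $\theta,p$, depending only on $h$, with the following property. Let $J$ have vertex weights $x$, and let $L$ be an $h$-linkage in $J$. Let $I_1,\dots,I_p$ be disjoint subpaths of $L$, each of weight between 1 and 2. Suppose every two of them are joined by $\theta$ vertex-disjoint paths in $J$. Then in polynomial time one can find an equivalent linkage $L'$ in $J$ with
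$$x(V(L)\setminus V(L'))\ge1.$$

*Proof.* Put $N=2\Gamma+2$ and $g=(w+1)N$. Take $\theta$ from Fact C and put $p=3\theta$.

*A rooted grid.* Given a separation $(A,B)$ of order less than $\theta$, call $I_j$ *clean* if it avoids $V(A\cap B)$. By the hypothesis on disjoint paths, all clean subpaths lie on the same side. Put $(A,B)$ in $\mathcal T$ if they lie in $V(B)\setminus V(A)$. Any three separations of order less than $\theta$ have a common clean subpath, so $\mathcal T$ is a tangle of order $\theta$.

Let $a_j$ be an end of $I_j$, and let $X=\{a_1,\dots,a_g\}$. If $(A,B)\in\mathcal T$ has order less than $g$, then one of $I_1,\dots,I_g$ is clean, so $X\not\subseteq V(A)$. By Facts C and B, we can find a model of the $g\times g$ grid with one vertex of $X$ in each branch set of the first column.

*An unused block.* Partition the grid into $(w+1)^2$ subgrids of size $N\times N$. Call the union of the branch sets of such a subgrid a *block*. The blocks are disjoint and connected. Their adjacency graph contains the $(w+1)\times(w+1)$ grid, which has treewidth $w+1$. By Lemma 5(a), we can find a linkage $L_1$ equivalent to $L$ that misses some block $D$.

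*Attaching weight to the block.* Renumber the subpaths so that the $N$ grid rows through $D$ have roots $a_1,\dots,a_N$. These rows contain disjoint paths $Q_1,\dots,Q_N$, where $Q_j$ starts in $D$ and ends at $a_j$. Let $\mu$ equal $x$ on $I_1\cup\dots\cup I_N$ and zero elsewhere. If $\mu(D)\ge1$, return $L_1$.

Otherwise, apply Lemma 7. Each resulting set $B_j$ is connected and meets $D$, so every component of $J[B_j\setminus D]$ is adjacent to $D$. Over all $j$, these components are disjoint, have $\mu$-weight at most 3 each, and have total $\mu$-weight at least $N/2-1=\Gamma$.

Lemma 6, applied to $L_1$, now gives an equivalent linkage that misses $\mu$-weight at least 1. Since $\mu\le x$ and $\mu$ is supported on $L$, this is the required linkage. ∎

## 4. Shortening or cutting

Let $\varphi(t)=t\ln(1+t)$. For a graph $G$ with weights $x$, define
$$\Phi(G)=\sum_{C\text{ a component of }G}\varphi(x(C)).$$
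The function $\varphi$ is increasing and superadditive, so $0\le\Phi(G)\le\varphi(x(G))$.

Take $\theta,p$ from Lemma 8. For $m\ge2$, put
$$\varepsilon=p^{-2},\qquad \beta(m)=6+4\ln\log_2m,\qquad \lambda(m)=2\theta\big(\beta(m)/\varepsilon+3\big).$$
The function $\lambda$ is increasing, and $\lambda(m)=O_h(\ln\ln(m+16))$.

The next proof applies Seymour's form of region growing [18] to the dual of a minimum-cost flow.

**Lemma 9.** Let $G$ be connected, with weights $x$ of total $m$. Let $A,B$ be disjoint vertex sets, each of weight at least 1. In polynomial time one can find either

- $\theta$ vertex-disjoint $A$–$B$ paths of total weight at most $\varepsilon$, or
- a nonempty set $S$ with $|S|\le\lambda(m)\,\big(\Phi(G)-\Phi(G-S)\big)$.

*Proof.* Call a partition $(U,S,W)$ of $V(G)$ a *cut* if there are no $U$–$W$ edges, $A\cap W=\emptyset$, and $B\cap U=\emptyset$. The sets $U,W$ may be empty, but $S$ is nonempty because $G$ is connected. The *gain* of the cut is
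$$\gamma=\varphi(m)-\varphi(x(U))-\varphi(x(W))\ \le\ \Phi(G)-\Phi(G-S).$$
For $q\in[0,m]$, put
$$\sigma(q)=\max\{1,\min\{q,m-q\}\},\qquad \psi(q)=\tfrac12\,\sigma(q)\ln\frac m{\sigma(q)}.$$
Since $1\le\sigma(q)\le m/2$, we have $\psi(q)\ge(\ln2)/2>1/3$. Direct integration gives
$$\int_0^m\frac{dq}{\psi(q)}=\frac4{\ln m}+4\ln\log_2m\le\beta(m).\tag{1}$$
We claim that every cut satisfies
$$\gamma\ge\psi(q)\quad\text{whenever }x(U)\le q\le x(U\cup S).\tag{2}$$
Let $a$ be the point of $[1,m-1]$ nearest to $q$. Both $x(U)$ and $x(W)$ are at most $m-1$, so $x(U)\le a$ and $x(W)\le m-a$. Also $\sigma:=\sigma(q)=\min\{a,m-a\}$. Therefore
$$\gamma\ge\varphi(m)-\varphi(\sigma)-\varphi(m-\sigma)\ge\sigma\ln\frac{1+m}{1+\sigma}\ge\frac\sigma2\ln\frac m\sigma.$$
The last step uses that $(1+t)^2/t$ increases for $t\ge1$. This proves (2). In particular, every cut has gain greater than $1/3$.

If there are no $\theta$ disjoint $A$–$B$ paths, Menger's theorem gives a cut with $|S|<\theta<3\theta\gamma$, and we return $S$.

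Otherwise, compute $\theta$ disjoint $A$–$B$ paths of minimum total weight by minimum-cost flow. Return them if their weight is at most $\varepsilon$. If it is larger, flow integrality and LP duality give, in polynomial time, a function $z:V(G)\to\mathbb Q_{\ge0}$ and a number $R$ such that
$$(x+z)(P)\ge R\ \text{ for every $A$–$B$ path }P,\qquad \theta R-z(G)>\varepsilon.$$
In particular, $R>\varepsilon/\theta$ and $z(G)<\theta R$.

Put $\ell=x+z$. Let $d(v)$ be the least $\ell$-weight of a path from $A$ to $v$, counting both ends. For all but finitely many $t\in(0,R)$, the sets
$$U_t=\{v:d(v)<t\},\quad S_t=\{v:d(v)-\ell(v)<t<d(v)\},\quad W_t=\{v:t<d(v)-\ell(v)\}$$
partition $V(G)$. They form a cut, because $d-\ell=0$ on $A$, $d\ge R$ on $B$, and $d(v)-\ell(v)\le d(u)$ for every edge $uv$. Let $\gamma_t$ be its gain.

Define
$$\rho(t)=\int_0^t\sum_{v\in S_u}\frac{x(v)}{\ell(v)}\,du.$$
Vertices with $\ell(v)=0$ have weight zero and lie in no $S_u$. We have
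$$x(U_t)\le\rho(t)\le x(U_t\cup S_t),\qquad |S_t|=\rho'(t)+\sum_{v\in S_t}\frac{z(v)}{\ell(v)}.$$
By (1) and (2),
$$\int_0^R\frac{|S_t|}{\gamma_t}\,dt\le\int_0^R\frac{\rho'(t)}{\psi(\rho(t))}\,dt+3z(G)\le\beta(m)+3\theta R.$$
Since $R>\varepsilon/\theta$, some $t$ satisfies $|S_t|/\gamma_t\le\lambda(m)/2$.

There are at most $2|V(G)|+1$ distinct cuts of this form. Compute each gain to additive error $1/20$, and return the cut with the smallest estimated ratio. All gains exceed $1/3$, so this loses less than a factor of 2. ∎

Put $c=2ph$.

**Lemma 10.** Let $G$ have weights $x\le1$ of total at most $m$, where $m\ge2$. Given an $h$-linkage $L$, one can find in polynomial time either

- an equivalent linkage of weight at most $c$, or
- a nonempty set $S$ with $|S|\le\lambda(m)\,\big(\Phi(G)-\Phi(G-S)\big)$.

*Proof.* Suppose $x(L)>c$. Then some path of $L$ has weight greater than $2p$. Since $x\le1$, we can greedily choose $p$ disjoint subpaths of it, each of weight between 1 and 2.

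Apply Lemma 9 to each pair of these subpaths, in the component of $G$ containing them. If any call returns a set $S$, return it.

Otherwise, let $J$ be the union of $L$ and all the returned paths. Then
$$x(V(J)\setminus V(L))\le\binom p2\varepsilon\le\tfrac12.$$
Lemma 8, applied in $J$, gives an equivalent linkage $L'$ with $x(L')\le x(L)-1+\frac12$. Replace $L$ by $L'$ and repeat. There are at most $2|V(G)|$ repetitions. ∎

**The cutting process.** Let $x$ be any weight function on $G$ of total $m\ge2$. Start with $Z=\{v:x(v)>1\}$. Submit any sequence of $h$-linkages to Lemma 10, each in the current graph $G-Z$. Whenever the lemma returns a set $S$, add it to $Z$.

The set $Z$ grows at most $n$ times. The decreases in $\Phi$ telescope, so at all times
$$|Z|\le m+\lambda(m)\varphi(m)=O_h(m\Lambda(m)).\tag{3}$$

*Proof of Theorem 3.* If $m<2$, take $Z=\emptyset$. Otherwise, run the cutting process. As long as some $h$-linkage in $G-Z$ has no equivalent linkage of weight at most $c$ in $G-Z$, submit it. Each submission enlarges $Z$, so the process ends, and (3) bounds $|Z|$. ∎

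## 5. The approximation algorithm

We do not need to find a minimum-weight obstruction or to solve the covering LP. Instead we use standard multiplicative reweighting, as in [19].

**Lemma 11.** Let $|V|=n$ and $k\ge1$, and let $y:V\to\mathbb R_{\ge0}$ satisfy $y(V)\le k$. Start with $\omega\equiv1$. In each round, suppose we receive $a\in[0,1]^V$ with
$$\langle a,\omega\rangle\le\frac{\omega(V)}{6k},\qquad\langle a,y\rangle\ge\frac13,$$
and replace each $\omega(v)$ by $(1+a_v)\,\omega(v)$. Then there are at most $16k\ln n$ rounds.

*Proof.* After $T$ rounds, $\omega(V)\le n\exp(T/(6k))$. By averaging with respect to $y$, the values $a_v$ sum to at least $T/(3k)$ at some vertex $v$. Since $1+s\ge2^s$ on $[0,1]$, this vertex has $\omega(v)\ge2^{T/(3k)}$. The claim follows from $(\ln2)/3-1/6>1/16$. ∎

**Proposition 12.** Let $\mathcal M$ be a family of nonempty $h$-linkages in $G$ that is closed under equivalence. Let $\tau^*$ be the least total weight of a fractional hitting set for $\mathcal M$. Suppose that, given $Z$, we can in polynomial time find a member of $\mathcal M$ avoiding $Z$ or decide that none exists. Then in polynomial time we can find a hitting set of size $O_h(\tau^*\Lambda(\tau^*))$.

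*Proof.* If $\mathcal M$ is empty, return $\emptyset$. Otherwise $1\le\tau^*\le n$. For $k=1,2,\dots$, reset $\omega\equiv1$ and perform up to $\lfloor16k\ln n\rfloor+1$ rounds.

In each round, put $x=6ck\,\omega/\omega(V(G))$ and start a new cutting process. Repeat the following steps.

1. If $Z$ meets every member of $\mathcal M$, output $Z$ and halt.
2. Otherwise, submit a member that avoids $Z$. If this enlarges $Z$, return to step 1.
3. Otherwise, we obtain an equivalent linkage $M\in\mathcal M$ with $x(M)\le c$. Double $\omega$ on $V(M)$ and end the round.

In step 3, the indicator vector $a$ of $V(M)$ satisfies $\langle a,\omega\rangle\le\omega(V(G))/(6k)$. It also satisfies $\langle a,y\rangle\ge1$ for an optimal fractional hitting set $y$. By Lemma 11, the algorithm halts with $k\le\lceil\tau^*\rceil$.

Inequality (3), with $m=6ck$, bounds the size of the output. There are polynomially many rounds, and all weights have polynomially many bits. ∎

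*Proof of Theorem 1.* First consider topological minors. Encode a subdivision of $H\in\mathcal F$ by a linkage with the same vertex set. Each branch vertex is a one-vertex path, and the interior of each subdivided edge, if nonempty, is another path. This uses at most $|V(H)|+|E(H)|$ paths.

Every equivalent linkage also encodes a subdivision of $H$, since the ends of its paths are still adjacent to the appropriate branch vertices. So the family $\mathcal M$ of all these encodings is closed under equivalence. A vertex set is an obstruction exactly when it contains the vertex set of a member of $\mathcal M$. Fact B supplies the search routine, and Proposition 12 applies. The graph $H$ need not be connected.

For minors, recall that a minimal subgraph with an $H$-minor is a subdivision of a graph that has an $H$-minor and whose size is bounded in terms of $H$. Thus excluding $\mathcal F$ as minors is the same as excluding some finite family as topological minors. ∎

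**Immersions.** The same guarantee holds for deleting the fewest *edges* to destroy all immersions of a finite family of graphs, each having an edge. The edge-disjoint paths of an immersion form a linkage in the line graph. An equivalent linkage gives disjoint connected edge sets, each containing the first and last edges of the corresponding path. So it again contains an immersion. Apply Proposition 12 in the line graph to these linkages and all linkages equivalent to them.

**The lower bound for Corollary 2.** This is the standard Erdős–Pósa example. Let $H$ contain a cycle, and let $G$ be an $n$-vertex bounded-degree expander of girth $\Omega(\log n)$. Uniform weights give $\tau^*=O(n/\log n)$. The treewidth of $G$ is $\Omega(n)$, whereas $H$-minor-free graphs have treewidth $O_H(\sqrt n)$ [20]. Hence $\tau=\Omega(n)$. Taking $k=\Theta(n/\log n)$ with $k>\tau^*$ shows that $\Omega(k\log k)$ vertices are needed.

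## 6. Proof of Theorem 4

Replace $\mathcal G$ by the class of graphs all of whose components lie in $\mathcal G$. This does not change the admissible sets. The new class is minor-closed, and its finitely many excluded minors are connected. So we may take $\mathcal M$ as in Section 5 with every member having a connected vertex set.

**Lemma 13.** Given $W\subseteq V(G)$ and an integer $k\ge1$ greater than the $\mathcal G$-treewidth of $G$, one can find in polynomial time a set $Z$ of size at most $K=O(k\Lambda(k))$ such that every component of $G-Z$ is in $\mathcal G$ or contains at most $3|W|/4$ vertices of $W$.

*Proof.* We first show that some set $S$ of size at most $k$ has this property with $1/2$ in place of $3/4$. Take an admissible set $X$ and a tree decomposition of its torso with bags of size at most $k$. For each component $C$ of $G-X$, attach a leaf bag $N[C]$ to a bag containing $N(C)$. This is a tree decomposition of $G$, so deleting some bag leaves components with at most $|W|/2$ vertices of $W$ each. Let $S$ be that bag if it is an original bag, and let $S=N(C)$ if it is a new leaf bag $N[C]$.

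Now start with $\omega\equiv1$. In each round, start a cutting process for $x=12ck\,\omega/\omega(V(G))$. If $Z$ has the required property, output it.

Otherwise, $G-Z$ has a component $C\notin\mathcal G$ with $|W\cap C|>3|W|/4$. Submit a member of $\mathcal M$ in $C$, to obtain $M\in\mathcal M$ in $C$ with $x(M)\le c$. Then, for each $u\in W\cap C$, submit a path in $C$ from $u$ to $M$, to obtain such a path $P_u$ with $x(P_u)\le c$. If any submission enlarges $Z$ instead, go back to testing $Z$.

If no submission enlarges $Z$, let $a$ be the average of the indicator vectors of $V(M)\cup V(P_u)$ over $u\in W\cap C$. Then $\langle a,x\rangle\le2c$, so $\langle a,\omega\rangle\le\omega(V(G))/(6k)$.

We also have $\langle a,\mathbf 1_S\rangle\ge1/3$. This is clear if $S$ meets $M$. Otherwise, $M$ lies in a component of $G-S$ that is not in $\mathcal G$. That component contains at most $|W|/2<\frac23|W\cap C|$ vertices of $W$, and $S$ meets $P_u$ for every $u$ outside it.

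Update $\omega$ using $a$ and end the round. Lemma 11, with $y=\mathbf 1_S$, bounds the number of rounds, and (3) bounds $|Z|$. ∎

We finish with the usual recursive construction of a tree decomposition [10, 11]. It processes connected sets $C$ with $|N(C)|\le4(K+1)$, starting with the components of $G$ and with $X=\emptyset$.

If $G[C]\in\mathcal G$, do nothing. Otherwise, apply Lemma 13 to $G$ with $W=N(C)$, pick $v\in C$, and put $Y=(Z\cap C)\cup\{v\}$. Add $Y$ to $X$ and create the bag $N(C)\cup Y$.

Each component $C'$ of $G[C]-Y$ has its neighbourhood in this bag and lies in a component of $G-Z$. If $C'\notin\mathcal G$, that component is not in $\mathcal G$ either, so
$$|N(C')|\le \tfrac34|W|+|Z|+1\le4(K+1).$$
Recurse on each such $C'$, attaching its bag as a child of the current bag.

Each bag adds a new vertex to $X$, so there are at most $n$ bags. The final set $X$ is admissible. The bags have size at most $5(K+1)$ and, after joining the resulting trees arbitrarily, form a tree decomposition of its torso.

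Since $t$ is unknown, try $k=1,2,\dots$, abandoning a value when the round bound of Lemma 11 is exceeded. We succeed by $k=t+1$, which gives the claimed width.

Finally, recursively deleting centroid bags turns a tree decomposition with bags of size at most $b$ into an elimination forest of depth $O(b\log n)$. We have $t\le e$, and $X=\emptyset$ when $e=0$. This gives the claimed depth. ∎

## 7. What remains open

These results concern unit deletion costs. They do not decide whether a constant-factor approximation exists, although the lower bound in Section 5 shows that the natural LP cannot certify one. I also do not know whether the $\log\log$ factor can be removed, or whether Corollary 2 holds with half-integral packings.
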